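\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\tG}{\widetilde G}
\newcommand{\tL}{\widetilde L}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Quasilinear waves on Kerr--AdS]{Global existence and asymptotic behavior of quasilinear waves on Kerr--anti-de Sitter black holes with a dissipative boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quasilinear wave equations with conformal mass on Kerr--anti-de Sitter black holes, under a dissipative boundary condition at infinity. First, for every black hole satisfying the Hawking--Reall bound and every strength of the dissipation, we show that solutions are global if their basic energy is small in terms of a higher-order norm, whose size is unrestricted. No null condition is needed. Second, we show that these solutions decay faster than any inverse power of time. Third, we show that the range of parameters is sharp: on every subextremal black hole that strictly violates the bound, weak dissipation leaves an exponentially growing mode.
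\end{abstract}
\maketitle

\section{Introduction}

\subsection{The model}
For $M>0$ and $|a|<1$, the Kerr--anti-de Sitter (Kerr--AdS) metric with cosmological constant $-3$ is
\[
g=-\frac{\Delta}{\varrho^2}\Big(d\hat t-\frac{a\sin^2\theta}{\Xi}d\hat\varphi\Big)^2+\frac{\varrho^2}{\Delta}dr^2+\frac{\varrho^2}{\Delta_\theta}d\theta^2+\frac{\Delta_\theta\sin^2\theta}{\varrho^2}\Big(a\,d\hat t-\frac{r^2+a^2}{\Xi}d\hat\varphi\Big)^2,
\]
where
\[
\Delta=(r^2+a^2)(1+r^2)-2Mr,\quad \Delta_\theta=1-a^2\cos^2\theta,\quad \varrho^2=r^2+a^2\cos^2\theta,\quad \Xi=1-a^2.
\]
We always assume that the black hole is subextremal, that is, the largest root $r_+>0$ of $\Delta$ exists and is simple. The event horizon $\{r=r_+\}$ is generated by the Killing field
\[
K=\partial_{\hat t}+aZ,\qquad Z=\frac{\Xi}{r_+^2+a^2}\,\partial_{\hat\varphi}.
\]
Hawking and Reall \cite{HR} observed that $K$ is timelike in the whole exterior if
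\begin{equation}\label{HR}
r_+^2>|a|.
\end{equation}

We consider the equation
\begin{equation}\label{model}
\Box_g\phi+2\phi=\mathcal Q(\phi,\nabla\phi,\nabla^2\phi),
\end{equation}
where $\mathcal Q$ is quasilinear and at least quadratic. With the conformal mass term $2\phi$, this is the usual scalar model for the Einstein equations with negative cosmological constant; see \cite{HLSW}. Infinity is timelike, so a boundary condition is needed. We impose
\begin{equation}\label{modelbc}
r^2\partial_r(r\phi)+\beta K(r\phi)\longrightarrow0\qquad\text{as }r\to\infty,
\end{equation}
where $\beta>0$ is an axisymmetric function on the sphere. This describes a partially absorbing boundary that rotates with the black hole. For $a=0$ and $\beta=1$ it is the optimally dissipative condition of \cite{HLSW}. The limits $\beta\to0$ and $\beta\to\infty$ are the reflecting Neumann and Dirichlet conditions.

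\subsection{Related literature}
Under reflecting conditions, boundedness of linear waves on Kerr--AdS was studied by Holzegel \cite{Ho} and by Holzegel and Warnick \cite{HW}. For Dirichlet conditions, Holzegel and Smulevici \cite{HS1,HS2} proved that the decay is logarithmic and no better. Kehle and Moschidis \cite{KM} recently established weakly turbulent behavior for a nonlinear scalar model on Schwarzschild--AdS. When \eqref{HR} fails, the energy associated with $K$ is indefinite \cite{GHIW}, and Dold \cite{Do} constructed growing modes for suitable combinations of the black hole parameters and the Klein--Gordon mass.

Under dissipative conditions, Holzegel, Luk, Smulevici and Warnick \cite{HLSW} proved decay for linear fields on pure AdS. They also showed that trapping at infinity forces a loss of derivatives. The closest work to ours is that of Tullini \cite{Tu}, which gives boundedness and decay for the linear conformal wave equation on Schwarzschild--AdS.

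Quasilinear waves on black holes have been treated for positive cosmological constant by Hintz and Vasy \cite{HV}, and in the asymptotically flat case by Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT}. The latter authors raise the problem of nonlinear stability on Kerr--AdS with dissipative boundary conditions. They suggest that it should be tractable once a linear integrated decay estimate is available. We know of no earlier proof of such an estimate for $a\neq0$, and of no such quasilinear result even for $a=0$.

\subsection{Main contributions}
We solve this problem for \eqref{model}--\eqref{modelbc} in the full range \eqref{HR}, proving both the linear estimate and the nonlinear theorem. We also show that no result valid for all $\beta>0$ can hold when $r_+^2<|a|$.

The strategy is taken from the work of Benabbas and Said-Houari \cite{BS} on nonlinear acoustics; see also \cite{BCL}. One propagates a small lower-order energy together with a bounded higher-order energy, and interpolation between them closes a continuity argument. In \cite{BS} the dissipation controls the energy, whereas here it does so only after a loss of derivatives. As in the two-tier method of Guo and Tice \cite{GT}, interpolation turns any finite loss into fast decay. Consequently, we need no sharp analysis of trapping. A crude resolvent bound is enough, and we obtain it from Descartes' rule of signs.

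\subsection{Outline of the presentation}
Section \ref{S2} rewrites the problem on a spatially compact domain, and Section \ref{S3} states the results. Section \ref{S4} contains the boundedness and integrated decay estimates. The theorems are proved in Section \ref{S5}.

\section{Statement of the problem}\label{S2}
Put $x=1/r$, $x_+=1/r_+$, $y=x/x_+$, $\varrho_+^2=r_+^2+a^2\cos^2\theta$, and
\[
\mu=x^4\Delta=1+(1+a^2)x^2-2Mx^3+a^2x^4,\qquad A=1+a^2x^2,\qquad B=a(1-y^2).
\]
Then $\mu(x_+)=0$ and $\mu'(x_+)<0$, so $B/\mu$ is smooth. Also $a^2\mu\le a^2(1+x^2)A<A^2$.

Let $0\le\chi_0(x)\le1$ equal $1$ near $x_+$ and be supported where $x>0$ and $\mu<A^2$. Set $b=\chi_0\sqrt{A^2-\mu}$ and
\[
t=\hat t-\int_0^x\frac b\mu\,dx,\qquad \varphi=\hat\varphi-\frac{a\Xi}{r_+^2+a^2}\,\hat t .
\]
In the coordinates $(t,x,\theta,\varphi)$ we have $K=\partial_t$, and $G=\varrho^2g^{-1}$ is the symmetric tensor
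\begin{equation}\label{G}
G=\mu\,\partial_x^2-2b\,\partial_xK-\frac{(AK-BZ)^2-b^2K^2}{\mu}+\Delta_\theta\,\partial_\theta^2+\frac{(a\sin^2\theta\,K+\varrho_+^2Z)^2}{\Delta_\theta\sin^2\theta}.
\end{equation}
It is a smooth inverse Lorentzian metric on $\R\times[0,x_1]\times\Sp$ for some $x_1>x_+$. The level sets of $t$ are spacelike, because
\[
G(dt,dt)=-(1-\chi_0^2)\frac{A^2}{\mu}-\chi_0^2+\frac{a^2\sin^2\theta}{\Delta_\theta}<0 .
\]
All divergences and integrals refer to the measure $dt\,dx\,d\omega$. For $u=r\phi$, a direct computation gives
\[
r\varrho^2(\Box_g+2)\phi=Lu:=\Div\big(G(du,\cdot)\big)-Vu,
\]
where $V=V_0-2a^2\cos^2\theta$ and $V_0=2Mx-2a^2x^2$.

The terms of $G(dv,dv)$ that do not contain $Kv$ are $\mu|\partial_xv|^2+\gamma(dv)$, with
\[
\gamma(dv)=\Delta_\theta|\partial_\theta v|^2+\Big(\frac{\varrho_+^4}{\Delta_\theta\sin^2\theta}-\frac{B^2}{\mu}\Big)|Zv|^2 .
\]
Suppose that \eqref{HR} holds. Then $r_+\Delta'(r_+)=3r_+^4+(1+a^2)r_+^2-a^2>2r_+^4$. The identity
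\[
\Delta=(r^2-r_+^2)^2+\Delta'(r_+)(r-r_+)+(1+a^2+2r_+^2)(r-r_+)^2
\]
therefore gives
\begin{equation}\label{mu}
\mu\ge(1-y^2)^2+2y^3(1-y)\ge1-y\qquad\text{on }[0,x_+].
\end{equation}
In particular $B^2/\mu\le a^2<r_+^4$, so that
\begin{equation}\label{gamma}
\gamma(dv)\ge\Delta_\theta|\partial_\theta v|^2+\frac{r_+^4-a^2}{\sin^2\theta}|Zv|^2\ge c|\nabla_{\Sp}v|^2 .
\end{equation}
Thus $K$ is timelike for $0\le x<x_+$.

A quasilinear perturbation moves the horizon. We therefore work on the exterior together with a shrinking collar inside the black hole:
\[
\mathcal D=\bigcup_{t\ge0}\{t\}\times\Sigma_t,\qquad \Sigma_t=[0,x_++\delta(t)]\times\Sp,\qquad \delta(t)=\delta_0(1+t)^{-2}.
\]
Here $\delta_0\in(0,1)$ is any number that is small enough in terms of $M$ and $a$. We write $\Sigma=[0,x_+]\times\Sp$.

\textbf{Notation.} The symbol $\partial$ stands for any of $K$, $\partial_x$ and the three rotation fields of $\Sp$, and $\nabla$ is the product connection. The unknown may take values in $\R^n$. We put $\bu=(u,\partial u)$ and
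\[
E_k(t)=\|\bu(t)\|_{H^k(\Sigma_t)}^2\simeq\|u(t)\|^2_{H^{k+1}}+\|Ku(t)\|_{H^k}^2 .
\]
A norm without a subscript is a spatial $L^2$ norm. The constants $c$, $C$, and those hidden in $\lesssim$, never depend on time or on the solution.

The precise form of \eqref{model}--\eqref{modelbc} is
\begin{equation}\label{P}
\left\{
\begin{aligned}
&Lu=\mathcal N[u]:=h(p,\bu)\cdot\nabla^2u+F(p,\bu),&&p\in\mathcal D,\\
&\partial_xu=\beta Ku&&\text{at }x=0,\\
&(u,Ku)=(u_0,u_1)&&\text{at }t=0 .
\end{aligned}\right.
\end{equation}

\begin{assumption}\label{A1}
The bound \eqref{HR} holds, and $\beta\in C^\infty(\Sp)$ satisfies $\beta>0$ and $Z\beta=0$. The symmetric contravariant tensor $h$ and the function $F$ are smooth for $\bu$ near $0$, with all derivatives bounded uniformly in $t$. Moreover,
\[
h=O(|\bu|),\qquad F=O(|\bu|^2),\qquad h(dx,\cdot)=0\ \text{ at }x=0 .
\]
\end{assumption}

\begin{assumption}\label{A2}
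The data are smooth and compatible to all orders. That is, the functions $K^ju|_{t=0}$ computed from the equation satisfy $\partial_xK^ju=\beta K^{j+1}u$ at $x=0$ for all $j\ge0$.
\end{assumption}

Assumption \ref{A2} holds, for instance, for smooth data that vanish near $x=0$. Assumption \ref{A1} covers $\Box_g\phi+2\phi=\pm\phi^3$. It also covers the membrane equation
\[
\Box_g\phi+2\tan\phi=\frac{\operatorname{Hess}_g\phi\,(\operatorname{grad}_g\phi,\operatorname{grad}_g\phi)}{1+g^{-1}(d\phi,d\phi)},
\]
for which $h=O(x^2)$. We write $\tG=G-h$ and $\tL=L-h\cdot\nabla^2$.

\subsection{Local well-posedness}
\begin{theorem}\label{local}
Under Assumption \ref{A1} there is $\eta_1>0$ with the following property. For smooth compatible data at a time $t_0\geq0$ with $E_3(t_0)^{1/2}\le\eta_1\delta(t_0)$, problem \eqref{P} has a unique smooth solution on $\mathcal D\cap\{t_0\le t\le t_1\}$ for some $t_1>t_0$.
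\end{theorem}

\begin{proof}
We use a standard result \cite[Chapter 11]{BGS}. A quasilinear symmetric hyperbolic system with noncharacteristic boundary and maximal, strictly dissipative linear boundary conditions has a unique smooth local solution for smooth data compatible to all orders.

The reduction to this result follows \cite{KRSW}. Take a future timelike field $N$ equal to $K-\varepsilon\partial_x$ near $x=0$. Regard $\xi=du$ as a new unknown, and impose $Nu=\xi(N)$, $\iota_Nd\xi=0$ and the wave equation. The last two equations form a symmetric hyperbolic system with principal part
\[
(N^i\tG^{jl}-N^j\tG^{il}-N^l\tG^{ij})\nabla_i\xi_j .
\]
If $\xi'$ is the tangential part of $\xi$, the total outward flux at $x=0$ is
\[
\varepsilon|u|^2+2\xi_x\cdot\xi(K)-\varepsilon|\xi_x|^2+\varepsilon\tG(\xi',\xi').
\]
For small $\varepsilon$, this form is positive definite on $\{\xi_x=\beta\xi(K)\}$ by \eqref{gamma}. It is negative definite on the complementary space $\{u=0,\ \xi'=0\}$. The boundary $x=x_++\delta(t_0)$ is spacelike and outgoing for a short time, so it needs no condition. Finally, $\mathcal L_N(\xi-du)=0$ and $N$ points outward at both boundaries. Hence $\xi=du$.
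\end{proof}

\section{Main results}\label{S3}

\begin{theorem}[\textbf{Global existence}]\label{T1}
Let Assumptions \ref{A1} and \ref{A2} hold, and let $M_0>0$ be any number with
\[
\|u_0\|_{H^{33}}^2+\|u_1\|_{H^{32}}^2\le M_0 .
\]
There is $\eta_0=\eta_0(M_0)>0$ such that, if
\[
\|u_0\|_{H^1}^2+\|u_1\|_{L^2}^2\le\eta_0,
\]
then \eqref{P} has a unique smooth solution on $\mathcal D$. For all $k\ge0$ and $t\ge0$, it satisfies $E_k(t)\le C_kE_k(0)$.
\end{theorem}

\begin{theorem}[\textbf{Decay rate}]\label{T2}
For all $k\ge7$ and $0\le j\le k$, the solution of Theorem \ref{T1} satisfies
\[
E_j(t)\le C_kE_k(0)\,(1+t)^{-(k-j)/7}.
\]
In particular, $r\phi$ and all its derivatives decay faster than any inverse power of $t$, uniformly up to the horizon and up to infinity.
\end{theorem}

\begin{theorem}[\textbf{Sharpness}]\label{T3}
Suppose that $r_+^2<|a|$, and let $\vartheta\in\R$. There is $\beta_0>0$ such that, for every constant $\beta\in[0,\beta_0)$, the problem
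\[
Lu=0,\qquad \partial_xu=\beta(K+\vartheta Z)u\ \text{ at }x=0
\]
has a solution $e^{-i\sigma t}w$ with $\im\sigma>0$ and $0\ne w\in C^\infty(\Sigma)$.
\end{theorem}

\subsection{Discussion of the main results}
\begin{enumerate}
\item[1.] One can take $\eta_0=cM_0^{-31}$, where $c$ depends only on $M$, $a$, $\delta_0$, $\beta$, $h$ and $F$. We have not optimized the number of derivatives or the exponent $1/7$.
\item[2.] The inner boundary of $\mathcal D$ is spacelike for $\tG$. Hence nothing beyond it can influence the solution on $\mathcal D$.
\item[3.] Theorem \ref{T3} allows the boundary to rotate with any angular velocity. For example, $\vartheta=-a$ gives the field $\partial_{\hat t}$, which is timelike at infinity for all parameters.
\item[4.] We do not treat the borderline case $r_+^2=|a|$, other Klein--Gordon masses, or the Einstein equations themselves. In Theorems \ref{T1} and \ref{T2} we use that the boundary condition is defined by $K$.
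\end{enumerate}

\subsection{Some useful inequalities}
The following inequalities hold uniformly on the domains $\Sigma_t$. We have $H^3\hookrightarrow W^{1,\infty}$, the interpolation inequality
\begin{equation}\label{interp}
E_j\lesssim E_0^{1-j/k}E_k^{j/k},\qquad 0\le j\le k,
\end{equation}
and, for spatial derivatives, the Gagliardo--Nirenberg--Moser inequality
\begin{equation}\label{moser}
\|\nabla^{k_1}w\cdots\nabla^{k_l}w\|\lesssim\|w\|_{L^\infty}^{l-1}\|w\|_{H^k},\qquad k_1+\dots+k_l\le k .
\end{equation}
Integrating the trace inequality over the collar gives
\begin{equation}\label{collar}
\int_{\Sigma_t\setminus\Sigma}|w|^2\lesssim\delta(t)\|w\|_{H^1(\Sigma_t)}^2 .
\end{equation}

\section{Energy analysis}\label{S4}
In this section Assumption \ref{A1} holds, and $u$ is a smooth solution for $0\le t<T$. We make the a priori assumption
\begin{equation}\label{boot}
E_3(t)^{1/2}\le\eta\,\delta(t),\qquad 0\le t<T,
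\end{equation}
where $\eta\le\eta_1$ is a small fixed number. Solving the equation for $K^2u$, we get $|\bu|+|\partial\bu|\lesssim\eta\delta$. So along the solution
\begin{equation}\label{hsmall}
|h|+|\nabla h|\le\varepsilon\delta,
\end{equation}
with $\varepsilon$ as small as we like. The smallness required of $\delta_0$ and $\eta$ will not depend on the order of differentiation.

\subsection{Energy functionals}
For a field $N=N^tK+N^x\partial_x$ with coefficients depending on $(t,x)$, let
\[
J^N=(Nv)\,\tG(dv,\cdot)-\tfrac12\tG(dv,dv)\,N .
\]
Then
\begin{equation}\label{div}
\Div J^N=(\tL v+Vv)\,Nv+\mathcal B^N+O(\varepsilon\delta)|\partial v|^2,
\end{equation}
where
\[
\mathcal B^N=G(dv,dN^t)Kv+G(dv,dN^x)\partial_xv-\tfrac12(\Div N)G(dv,dv)-\tfrac12N^x(\partial_xG)(dv,dv).
\]

The outward conormal of the inner boundary is $\nu=dx-\delta'dt$. Since $\delta'<0$, we have $G(\nu,\nu)\le\mu\le-c\delta$ and $G(\nu,dt)\le-b$. By \eqref{hsmall}, this boundary is spacelike and outgoing for $\tG$. Suppose that $N$ is a nonnegative multiple of a future $\tG$-timelike field. Then the flux through the inner boundary is nonnegative, and
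\begin{equation}\label{identity}
\frac d{dt}\int_{\Sigma_t}\big(-J^N(dt)\big)+\int_{\{x=0\}}J^N(dx)\le-\int_{\Sigma_t}\Div J^N .
\end{equation}

We next construct a red-shift field, following Dafermos and Rodnianski \cite{DR}. Let $Y=\zeta(x)\partial_x$, where $\zeta=0$ near $x=0$ and $\zeta(x_+)=1$. The terms of $\mathcal B^Y$ that do not contain $Kv$ are
\[
\tfrac12(\zeta'\mu-\zeta\mu')|\partial_xv|^2-\tfrac12(\zeta'\gamma+\zeta\,\partial_x\gamma)(dv).
\]
We take $-\zeta'(x_+)$ so large that this form is positive definite at $x_+$. Let $G_\flat$ be the metric with inverse $G$. At $x_+$ we have $G(dx,\cdot)=-bK$, hence $G_\flat(K,Y)=-1/b$. So there is $x_0\in(0,x_+)$ such that, after decreasing $x_1$,
\begin{equation}\label{red}
\mathcal B^Y\ge c|\partial v|^2-C|Kv|^2,\quad \zeta\ge\tfrac12,\quad \mu'<0,\quad G_\flat(K,Y)\le-c\qquad\text{on }[x_0,x_1].
\end{equation}
The field $K$ is uniformly timelike on $[0,x_0]$, and $G_\flat(K,K)\le C\delta$ on $\Sigma_t$. Therefore, for some $\kappa_*>0$,
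\[
G_\flat(K+\kappa Y,K+\kappa Y)\le C\delta-c\kappa\qquad\text{on }\Sigma_t,\quad 0\le\kappa\le\kappa_* .
\]
Choose $\Lambda$ large, and then $\delta_0$ and $\varepsilon$ small. The two fields
\[
N_*=K+\kappa_*Y,\qquad N_\delta=K+\Lambda\delta(t)Y
\]
are then future $\tG$-timelike on $\mathcal D$, and $N_*$ is uniformly so. The point of $N_\delta$ is that $\mathcal B^{N_\delta}=O(\delta)|\partial v|^2$ and $\delta$ is integrable in time.

Finally, we define
\[
q(w)=\int_\Sigma\mu|\partial_xw|^2+\gamma(dw)+V|w|^2,\qquad
\mathcal G[v]=\|v\|^2+\|Kv\|^2+\int_{\{x\le x_0\}}|\partial v|^2 .
\]

\subsection{Uniform boundedness}
\begin{proposition}\label{P1}
For every $k\ge0$ we have $E_k(t)\le C_kE_k(s)$ for $0\le s\le t<T$.
\end{proposition}
The proof follows four lemmas. The first handles the negative part of $V$ by Hardy inequalities, in the spirit of \cite{Ho,HW}.

\begin{lemma}\label{Lq}
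For $w\in C^\infty(\Sigma)$,
\[
q(w)\gtrsim\int_\Sigma\mu|\partial_xw|^2+|\nabla_{\Sp}w|^2+|w|^2 .
\]
\end{lemma}

\begin{proof}
If $\psi$ vanishes at both ends of an interval, expanding $\int P|w'+\psi w/P|^2\ge0$ gives
\[
\int P|w'|^2\ge\int(\psi'-\psi^2/P)|w|^2 .
\]
First take $P=\mu$ and $\psi=a^2x(1-y)$ on $[0,x_+]$. By \eqref{mu}, $\psi^2/\mu\le a^2x_+^2y(1-y)$. From $\Delta(r_+)=0$ and \eqref{HR},
\begin{equation}\label{V0}
\begin{aligned}
V_0&=(1+a^2+r_+^2-a^2x_+^2)y+2a^2x_+^2y(1-y)\\
&\ge(1+a^2)y+2a^2x_+^2y(1-y)\ge0 .
\end{aligned}
\end{equation}
Since $\psi'=a^2(1-2y)$, we obtain $\psi'-\psi^2/\mu+V_0\ge a^2+\Xi y$.

Next use the variable $z=\cos\theta$, with $P=(1-z^2)(1-a^2z^2)$ and $\psi=-a^2z(1-z^2)$. Here $\psi^2/P\le a^2z^2$, so $\psi'-\psi^2/P-2a^2z^2\ge-a^2$.

Adding the two inequalities and using \eqref{gamma} gives $q(w)\ge\Xi\int y|w|^2$. We also have
\[
c\int\mu|\partial_xw|^2+|\nabla_{\Sp}w|^2\le q(w)+2\|w\|^2 .
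\]
Since $\mu(0)=1$, for every $\epsilon>0$ we have $\|w\|^2\le\epsilon\int\mu|\partial_xw|^2+C_\epsilon\int y|w|^2$. These three estimates prove the lemma.
\end{proof}

\begin{lemma}\label{Lred}
Let $j\ge0$, and let $v$ be a smooth solution of $\tL v+j\mu'\partial_xv=f$. Then, with $\bv=(v,\partial v)$,
\[
\|\bv(t)\|^2\le C_j\Big(e^{-c(t-s)}\|\bv(s)\|^2+\sup_{[s,t]}\mathcal G[v]+\int_s^te^{-c(t-\tau)}\|f\|^2d\tau\Big).
\]
The same estimate holds for $L$ on $\R\times\Sigma$.
\end{lemma}

\begin{proof}
Take $N=\chi(x)N_*$, where $\chi\ge0$ vanishes near $x=0$ and equals $1$ for $x\ge x_0$. Let $\mathcal R=-\int_{\Sigma_t}J^N(dt)$. Then
\[
0\le\mathcal R\lesssim\|\bv\|^2\lesssim\mathcal R+\mathcal G[v].
\]
For $x\ge x_0$, \eqref{red} gives $-j\mu'\partial_xv\cdot(Kv+\kappa_*\zeta\partial_xv)\ge-Cj|Kv|^2$. By \eqref{div} and \eqref{red}, in this region
\[
\Div J^N\ge c|\partial v|^2-C_j(|v|^2+|Kv|^2+|f|^2).
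\]
For $x\le x_0$ we simply use $|\Div J^N|\le C_j(|\bv|^2+|f|^2)$. Thus \eqref{identity} yields
\[
\mathcal R'+c\mathcal R\le C_j(\mathcal G[v]+\|f\|^2),
\]
and we integrate this inequality. For $L$ on $\R\times\Sigma$ the inner boundary is null, and its flux is still nonnegative.
\end{proof}

\begin{lemma}\label{LK}
If $\tL v=f$ and $\partial_xv=\beta Kv$ at $x=0$, then
\[
\|\bv(t)\|^2\lesssim\|\bv(s)\|^2+\int_s^t\big(\delta\|\bv\|^2+\delta^{-1}\|f\|^2\big)d\tau .
\]
\end{lemma}

\begin{proof}
Let $\mathcal E=\int_{\Sigma_t}\big(-J^{N_\delta}(dt)+\frac12V|v|^2\big)$. At $x=0$ we have $\tG(dx,\cdot)=\partial_x$, so $J^{N_\delta}(dx)=\beta|Kv|^2\ge0$. By \eqref{div},
\[
\Div J^{N_\delta}=Vv\cdot Kv+O(|f||\bv|+\delta|\bv|^2).
\]
The first term cancels against the derivative of $\frac12\int V|v|^2$. That derivative also contains a term on the moving boundary, which is $O(|\delta'|)\|\bv\|^2$ by the trace inequality. Since $|\delta'|\le2\delta$, \eqref{identity} gives
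\[
\mathcal E'\le C(\delta\|\bv\|^2+\delta^{-1}\|f\|^2).
\]
Moreover,
\[
2\mathcal E=\int_{\Sigma_t}\big(-G(dt,dt)|Kv|^2+\mu|\partial_xv|^2+\gamma(dv)+V|v|^2\big)+O(\delta)\|\bv\|^2 .
\]
On $\Sigma$ we apply Lemma \ref{Lq}. In the collar we use $|\mu|\lesssim\delta$, \eqref{gamma} and \eqref{collar}. This gives $\mathcal G[v]\le C\mathcal E+C\delta_0\|\bv\|^2$.

Insert these bounds in Lemma \ref{Lred} with $j=0$, and take the supremum over $[s,t]$. The constants depend only on $M$ and $a$, so the term $C\delta_0\sup\|\bv\|^2$ is absorbed when $\delta_0$ is small.
\end{proof}

\begin{lemma}\label{Ltame}
For every spacetime derivative $\partial^\alpha$ of order $k$,
\[
\|\partial^\alpha\bu\|^2\le C_kE_k,\qquad \|\partial^\alpha\mathcal N[u]-h\cdot\nabla^2\partial^\alpha u\|^2\le C_k\delta^2E_k .
\]
\end{lemma}

\begin{proof}
The equation expresses $K\bu$ as a linear combination of $\bu$ and its first spatial derivatives, with coefficients that are smooth functions of $(p,\bu)$. By induction, $\partial^\alpha\bu$ is a sum of products of spatial derivatives of $\bu$ of total order at most $k$, with bounded coefficients. The first bound follows from \eqref{moser}.

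The second expression is a sum of such products with at least two factors. Each factor has order at most $k$, and the total order is at most $k+1$. If the total order is at most $k$, apply \eqref{moser} to $\bu$. Otherwise at least two factors are differentiated, and we apply \eqref{moser} to $(\bu,\nabla\bu)$ with $k-1$ in place of $k$. In both cases $\|\bu\|_{W^{1,\infty}}\lesssim\delta$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
We argue by induction on $k$. Fix $s$. Call a function \emph{controlled} if, for all $t\in[s,T)$, its squared $L^2(\Sigma_t)$ norm is at most
\[
C_k\Big(E_k(s)+\int_s^t\delta E_k\,d\tau\Big).
\]
Since $\delta$ is integrable, Gronwall's inequality reduces the proposition to showing that all derivatives of $u$ of order at most $k+1$ are controlled. If $k\ge1$, those of order at most $k$ are controlled by the induction hypothesis and Lemma \ref{Ltame}.

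A derivative of order $k+1$ has \emph{type} $i$ if it has the form $\partial^\alpha\Gamma u$, where $\Gamma$ is a product of $i$ factors from $\{K,Z\}$.

If $\Gamma$ has $k$ factors, then $v=\Gamma u$ satisfies the boundary condition, and $\|\tL v\|^2\lesssim\delta^2E_k$ by Lemma \ref{Ltame}. By Lemma \ref{LK}, $\bv$ is controlled. This settles type $k$, and also the case $k=0$.

Now let $0\le i<k$, and suppose that type $i+1$ is controlled. Put $w=\Gamma u$, where $\Gamma$ has $i$ factors, and let $j=k-i$. We must control the spatial derivatives of $w$ of order $j+1$.

Let $\widetilde P$ be the purely spatial second-order part of $\tL$, and let $\partial^\alpha$ be spatial of order $j-1$. By Lemma \ref{Ltame}, $\|\tL\partial^\alpha w\|^2\lesssim E_{k-1}$. The terms of $(\tL-\widetilde P)\partial^\alpha w$ have lower order or type $i+1$. Therefore
\begin{equation}\label{ell}
\widetilde P\,\partial^\alpha w\quad\text{is controlled.}
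\end{equation}

\emph{Step 1: away from the horizon.} The operator $\widetilde P$ has uniformly Lipschitz coefficients and is uniformly elliptic for $x\le(x_0+x_+)/2$. If $\partial^\alpha$ is purely angular, then $\partial_x\partial^\alpha w=\partial^\alpha(\beta Kw)$ at $x=0$. The function $\partial^\alpha(\beta Kw)$ and its first derivatives are controlled.

By \eqref{ell} and the $H^2$ estimate for the Neumann problem, the derivatives of $w$ of order $j+1$ with at most two factors $\partial_x$ are controlled on $\{x\le x_0\}$. The others follow in this region from \eqref{ell}, by induction on the number of factors $\partial_x$, because $\tG(dx,dx)\ge c$ there.

\emph{Step 2: transversal derivatives.} Let $v=\partial_x^jw$. By \eqref{G}, every term of $\partial_xG$ other than $\mu'\partial_x^2$ contains a factor $K$ or $Z$. Hence
\[
\tL v+j\mu'\partial_xv=f_1+f_2,
\]
where $f_1$ consists of terms of lower order or of type $i+1$, and $\|f_2\|^2\lesssim\delta^2E_k$. The functions $v$ and $Kv$ are controlled, and Step 1 bounds the remaining part of $\mathcal G[v]$. By Lemma \ref{Lred}, $\bv$ is controlled. This covers the derivatives of $w$ with $j$ or $j+1$ factors $\partial_x$.

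\emph{Step 3: the remaining derivatives.} By \eqref{gamma}, the angular part of $\widetilde P$ is uniformly elliptic on each sphere $\{x=\mathrm{const}\}$. The $H^2$ estimate on these spheres and \eqref{ell} bound the derivatives with $l\le j-1$ factors $\partial_x$ by controlled terms and by the derivatives with $l+1$ or $l+2$ such factors. Descending induction on $l$ shows that type $i$ is controlled.

Descending induction on $i$ finishes the proof.
\end{proof}

\subsection{Integrated decay}
\begin{proposition}\label{P2}
For $0\le s\le t<T$ we have $\int_s^tE_0\,d\tau\lesssim E_7(s)$.
\end{proposition}

We deduce this from a bound for $L_\sigma=e^{i\sigma t}Le^{-i\sigma t}$ on $\Sigma$, using Carter's separation of variables \cite{Ca}. For real $\sigma$, the operator
\[
\mathcal S_\sigma=-\frac1{\sin\theta}\partial_\theta\,\Delta_\theta\sin\theta\,\partial_\theta-\frac{(\varrho_+^2Z-i\sigma a\sin^2\theta)^2}{\Delta_\theta\sin^2\theta}-2a^2\cos^2\theta
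\]
is elliptic and self-adjoint on $\Sp$, and it commutes with $Z$. Choose an orthonormal basis of functions $S$ with $\mathcal S_\sigma S=\lambda S$ and $ZS=imS$. Here $\lambda\ge-2$ and $m\in\R$.

Suppose that $L_\sigma w=f$, and let $w_S(x)$ and $f_S(x)$ be the coefficients in this basis. Multiply both by $\exp(i\sigma\int_0^xb/\mu)$, and call the results $R$ and $H$. Then
\begin{equation}\label{ode}
(\mu R')'+\Big(\frac Q\mu-V_0\Big)R=H,\qquad Q=(\sigma A+mB)^2-\lambda\mu .
\end{equation}
We have $|R|=|w_S|$ and $|H|=|f_S|$, and $R=w_S$ near $x=0$. If $w$ is smooth on $\Sigma$, then
\begin{equation}\label{ingoing}
\mu R'-i\sigma A R\to0\qquad\text{as }x\to x_+ .
\end{equation}

\begin{lemma}\label{Lode}
Fix $\sigma_0,C_1>0$. If $|\sigma|\ge\sigma_0$ and $|\lambda|+m^2\le C_1\sigma^2$, then
\[
\sup|w_S|^2\lesssim\sigma^4\Big(|w_S'(0)|^2+\sigma^2|w_S(0)|^2+\sigma^2|w_S(x_+)|^2+\int_0^{x_+}|f_S|^2dx\Big).
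\]
\end{lemma}

\begin{proof}
We first show that $I=\{x\in[0,x_+]:Q(x)<0\}$ is an interval, possibly empty. If $\lambda\le0$, it is empty. If $\lambda>0$, then
\[
Q=q_0+q_2x^2+2M\lambda x^3+q_4x^4,\qquad Q(x_+)=\sigma^2A(x_+)^2>0 .
\]
Suppose that $I$ is not an interval. Then there are $0<x'<x''<x'''<x_+$ with $Q(x')<0\le Q(x'')$ and $Q(x''')<0$. So $Q$ has at least three roots in $(x',x_+)$, counted with multiplicity.

By Descartes' rule of signs, $Q$ then has exactly three positive roots, and its four coefficients alternate in sign. Since $2M\lambda>0$, this forces $q_0>0$. But then $Q$ has a fourth root in $(0,x')$, a contradiction.

The coefficients of $Q$ are $O(\sigma^2)$, so $Q\ge\sigma^2/2$ on a fixed neighborhood of $x_+$. Hence $\mu\ge c$ on $I$, and $c\le Q+\mu\le C\sigma^2$ outside $I$.

Outside $I$, put $e=|\mu R'|^2+(Q+\mu)|R|^2$. By \eqref{ode},
\[
e'=(Q+\mu)'|R|^2+2\re\big[\mu\overline{R'}\,(H+(V_0+1)R)\big],
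\]
and therefore
\[
\pm e'\le\Big(\big[\pm(\log(Q+\mu))'\big]_++C\Big)e+|H|^2 .
\]
A polynomial of degree at most four has at most two intervals of increase and two of decrease. So the integral of $[\pm(\log(Q+\mu))']_+$ over any interval disjoint from $I$ is at most $2\log(C\sigma^2)$.

Every point outside $I$ is joined to $0$ or to $x_+$ by such an interval. By \eqref{ingoing}, $e\to2\sigma^2A(x_+)^2|w_S(x_+)|^2$ as $x\to x_+$. Gronwall's inequality, started at the appropriate endpoint, now gives the claimed bound outside $I$.

On $I$ we have $V_0-Q/\mu\ge0$ by \eqref{V0}. Write $R=R_1+R_2$, where $R_1$ solves the homogeneous equation and $R_2$ vanishes at the ends of $I$. By the maximum principle, $R_1$ is bounded by the values of $R$ at the ends. Each end is either $0$ or a point outside $I$, so these values have already been estimated. Testing the equation of $R_2$ with $\overline{R_2}$ gives $\sup_I|R_2|\lesssim\|H\|_{L^2}$. This proves the lemma.
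\end{proof}

\begin{lemma}\label{Lres}
Let $\sigma\in\R$ and $w\in C^\infty(\Sigma)$. Put $f=L_\sigma w$ and $f_0=(\partial_xw+i\sigma\beta w)|_{x=0}$. Then
\[
\|w\|_{H^1}+|\sigma|\,\|w\|\lesssim(1+|\sigma|)^6\,\mathcal F,\qquad \mathcal F=\|f\|+\|f_0\|_{L^2(\Sp)} .
\]
\end{lemma}

\begin{proof}
Multiply the equation by $\overline w$, integrate over $\Sigma$, and take the real part. Since $\re(\partial_xw\,\overline w)=\re(f_0\overline w)$ at $x=0$,
\[
q(w)\lesssim(|\sigma|\|w\|+\mathcal F)\|w\|_{H^1}+\sigma^2\|w\|^2 .
\]
Apply Lemma \ref{Lred} to $e^{-i\sigma t}w$ and let $t\to\infty$. With Lemma \ref{Lq}, this gives $\|w\|_{H^1}^2\lesssim q(w)+\sigma^2\|w\|^2+\|f\|^2$. Hence
\begin{equation}\label{H1}
\|w\|_{H^1}\lesssim|\sigma|\|w\|+\mathcal F .
\end{equation}
This proves the lemma for $|\sigma|\le\sigma_0$, with $\sigma_0$ small.

Now let $|\sigma|\ge\sigma_0$. By \eqref{H1} and $\lambda\ge-2$,
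\[
\sum_S(|\lambda|+m^2)\|w_S\|^2\lesssim\|w\|_{H^1}^2+\sigma^2\|w\|^2\lesssim\sigma^2\|w\|^2+\mathcal F^2 .
\]
So, for $C_1$ large, the modes with $|\lambda|+m^2>C_1\sigma^2$ contribute at most $\frac12\|w\|^2+C\mathcal F^2$ to $\|w\|^2$. We apply Lemma \ref{Lode} to the other modes and sum. This yields
\begin{equation}\label{obs}
\|w\|^2\lesssim\sigma^4\Big(\sigma^2\int_{\{x=0\}}|w|^2+\sigma^2\int_{\{x=x_+\}}|w|^2+\mathcal F^2\Big).
\end{equation}
The imaginary part of $\int_\Sigma f\overline w$ gives
\[
\sigma\Big(\int_{\{x=0\}}\beta|w|^2+\int_{\{x=x_+\}}A|w|^2\Big)=\im\int_\Sigma f\overline w+\im\int_{\{x=0\}}f_0\overline w .
\]
Both boundary fluxes have the same sign. So the expression in parentheses in \eqref{obs} is at most $C(|\sigma|\mathcal F\|w\|+\mathcal F^2)$. It follows that $\|w\|\lesssim|\sigma|^5\mathcal F$, and \eqref{H1} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
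By Proposition \ref{P1} we may assume $t-s>2$. Take a cutoff $\chi$ in time that is supported in $(s,t)$ and equals $1$ on $[s+1,t-1]$. Its derivatives can be bounded independently of $s$ and $t$. The function $v=\chi u$ on $\R\times\Sigma$ satisfies
\[
Lv=\chi\mathcal N[u]+[L,\chi]u,\qquad(\partial_x-\beta K)v|_{x=0}=-\beta\chi'u .
\]
Apply Lemma \ref{Lres} to the Fourier transform of $v$ in time. Plancherel's theorem, the trace inequality and Lemma \ref{Ltame} give
\[
\int_{s+1}^{t-1}\int_\Sigma|\bu|^2\lesssim\int_s^t\delta^2E_7\,d\tau+\int_{[s,s+1]\cup[t-1,t]}E_6\,d\tau .
\]
By \eqref{collar}, the collar contributes at most $C\int_s^t\delta E_1\,d\tau$ to $\int_s^tE_0\,d\tau$. Proposition \ref{P1} bounds all these terms, as well as the two omitted time intervals, by $CE_7(s)$.
\end{proof}

\section{Global well-posedness, decay and sharpness}\label{S5}

\subsection{Proof of Theorem \ref{T1}}
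We may assume that the data are nonzero. Suppose that \eqref{boot} holds on $[0,T)$, and let $k\ge7$. For $2t<T$, Propositions \ref{P1} and \ref{P2} and inequality \eqref{interp} give
\[
tE_0(2t)\lesssim\int_t^{2t}E_0\,d\tau\lesssim E_7(t)\lesssim E_0(t)^{1-7/k}E_k(0)^{7/k}.
\]
Thus $X(t)=t^{k/7}E_0(t)/E_k(0)$ satisfies $X(2t)\le C_kX(t)^{1-7/k}$. Also $X\le C$ for $t\le1$. Induction over dyadic intervals shows that $X\le\max\{C,C_k^{k/7}\}$. Therefore
\begin{equation}\label{decay0}
E_0(t)\le C_k'E_k(0)(1+t)^{-k/7},\qquad0\le t<T .
\end{equation}

Take $k=32$. The lower-order and higher-order energies then satisfy
\[
E_0(t)\lesssim\eta_0,\qquad E_0(t)\lesssim M_0(1+t)^{-32/7},\qquad E_{32}(t)\lesssim M_0 .
\]
A second use of \eqref{interp} gives
\begin{equation}\label{improve}
E_3(t)\lesssim E_0(t)^{1/32}E_0(t)^{28/32}E_{32}(t)^{3/32}\lesssim(\eta_0M_0^{31})^{1/32}(1+t)^{-4}.
\end{equation}
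At $t=0$ this holds without \eqref{boot}. Choose $\eta_0M_0^{31}$ so small that \eqref{improve} implies $E_3^{1/2}\le\frac12\eta\delta$.

Let $T^*$ be the supremum of those $T$ for which a smooth solution satisfying \eqref{boot} exists on $[0,T)$. By Theorem \ref{local}, $T^*>0$. Suppose that $T^*<\infty$. By Proposition \ref{P1} and Lemma \ref{Ltame}, every derivative of $u$ is bounded. So $u$ extends smoothly to $t=T^*$, where its data are compatible and satisfy $E_3^{1/2}\le\frac12\eta\delta$.

Theorem \ref{local} extends $u$ beyond $T^*$, and \eqref{boot} persists for a short time by continuity. This contradicts the definition of $T^*$. Hence the solution is global, and the stated bounds are those of Proposition \ref{P1}. Uniqueness follows from Theorem \ref{local}. \qed

\subsection{Proof of Theorem \ref{T2}}
Estimate \eqref{decay0} now holds for all $t\ge0$ and all $k\ge7$. Inserting it and $E_k(t)\le C_kE_k(0)$ in \eqref{interp} gives the decay of $E_j$. The pointwise statement follows from Lemma \ref{Ltame} and Sobolev embedding. \qed

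\subsection{Proof of Theorem \ref{T3}}
The idea that negative $K$-energy signals instability appears in \cite{GHIW}. To obtain a growing mode from it, we use a theorem of Pontryagin and Naimark \cite{Na}: \emph{a commuting family of unitary operators on a Pontryagin space with $\kappa$ negative squares has a common invariant subspace of dimension $\kappa$.}

\emph{Step 1: the energy space.} The coefficient of $|Zw|^2$ in $\gamma$ equals $r_+^4-a^2<0$ at $x=0$, $\theta=\pi/2$. Take a bump function $w_0(x,\theta)$ supported near this point. Then $q(w_0e^{il\varphi})<0$ for a large integer $l$. From now on we consider only functions with this dependence on $\varphi$, on which $Z=im$.

In Steps 1--3 we use the time $\hat t$, which amounts to setting $b=0$ in \eqref{G}. Define
\[
W=\frac{A^2}\mu-\frac{a^2\sin^2\theta}{\Delta_\theta}\simeq\frac1\mu,\qquad U=m\Big(\frac{AB}\mu+\frac{a\varrho_+^2}{\Delta_\theta}\Big).
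\]
The function $U$ is real and bounded. For $C_0$ large, $\tilde q=q+C_0\|\cdot\|^2$ is equivalent to $\int\mu|\partial_xw|^2+|\nabla_{\Sp}w|^2+|w|^2$.

Let $\mathcal V$ be the $\tilde q$-completion of the smooth functions that vanish near $x_+$. Put $\mathcal W=L^2(W\,dx\,d\omega)$ and $\mathcal U=\mathcal V\cap\mathcal W$. We have
\[
\|w(x)\|^2_{L^2(\Sp)}\lesssim(1+|\log(x_+-x)|)\,\tilde q(w).
\]
Together with Rellich's theorem, this shows that $\mathcal V\subset L^2(\Sigma)$ is compact. So $q$ has a finite-dimensional kernel in $\mathcal V$ and a finite number $\kappa\ge1$ of negative squares.

A function $e^{-i\sigma\hat t}w$ with $w\in\mathcal U$ solves the problem if $\mathcal P(\sigma,\beta)w=0$, where $\mathcal P:\mathcal U\to\mathcal U^*$ is given by
\[
\langle\mathcal P(\sigma,\beta)w,\psi\rangle=q(w,\psi)-\int_\Sigma(2\sigma U+\sigma^2W)w\overline\psi-i\beta(\sigma-\vartheta m)\int_{\{x=0\}}w\overline\psi .
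\]

We claim that $\mathcal P(\sigma,0)$ is injective for real $\sigma$. Each separated coefficient $R$ of an element of its kernel solves \eqref{ode} with $H=0$. It is square integrable in the variable $s=\int_0^x dx/\mu$, in which the equation reads
\[
R_{ss}+\big(\sigma^2A(x_+)^2+O(e^{-cs})\big)R=0 .
\]
A nonzero solution is asymptotic to a nontrivial combination of $e^{\pm i\sigma A(x_+)s}$, or of $1$ and $s$ if $\sigma=0$. None of these is square integrable, so $R=0$.

\emph{Step 2: the case $\beta=0$.} Let $\iota$ be the identity map from $\mathcal W$ to $\mathcal V$ with domain $\mathcal U$. It is closed and densely defined. On $\mathcal V\times\mathcal W$, consider
\[
\mathcal A(w,v)=\big(\iota v,\ -\iota^*w+W^{-1}(C_0w+2iUv)\big).
\]
This is a bounded perturbation of a skew-adjoint operator, so it generates a $C_0$-group. Differentiation shows that the group preserves the form $q(w)+\|v\|_{\mathcal W}^2$. Since $\mathcal U$ is dense in $\mathcal V$, the radical of this form is $\ker q\times\{0\}=\ker\mathcal A$.

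The quotient by the radical is a Pontryagin space with $\kappa$ negative squares. By the theorem quoted above, there is a finite-dimensional invariant space $\mathcal Y$ that strictly contains $\ker\mathcal A$. It lies in the domain of $\mathcal A$.

Suppose that $\mathcal A|_{\mathcal Y}$ is nilpotent. Then some $(w,v)$ satisfies $0\ne\mathcal A(w,v)\in\ker\mathcal A$. This gives $0\ne v\in\mathcal U\cap\ker q$, contrary to Step 1.

So $\mathcal A|_{\mathcal Y}$ has an eigenvalue $-i\sigma_*\ne0$. The first component $w_*$ of an eigenvector is a nonzero element of $\mathcal U$ with $\mathcal P(\sigma_*,0)w_*=0$. By Step 1, $\sigma_*$ is not real. The equation has real coefficients in the variables $(x,\theta)$, so after conjugation we may assume that $\im\sigma_*>0$.

\emph{Step 3: small $\beta$.} For $\im\sigma>0$ we have $-\sigma^2\notin(-\infty,0]$. By the Lax--Milgram lemma, the form $\tilde q-\sigma^2\langle\cdot,\cdot\rangle_{\mathcal W}$ defines an isomorphism $\mathcal U\to\mathcal U^*$. The operator $\mathcal P$ differs from it by a compact operator, so $\mathcal P$ is Fredholm of index zero.

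Moreover, $\mathcal P(\cdot,0)$ is holomorphic, and it is invertible far out on the imaginary axis. By the analytic Fredholm theorem, it is invertible on a small circle around $\sigma_*$. On this circle, $\mathcal P(\cdot,\beta)^{-1}$ is uniformly bounded for small $\beta$.

If $\mathcal P(\cdot,\beta)$ were invertible in the whole disc, the maximum principle would give the same bound at $\sigma_*$. This is impossible for small $\beta$, because $\mathcal P(\sigma_*,\beta)w_*=O(\beta)$. Hence $\mathcal P(\sigma,\beta)w=0$ for some $\sigma$ in the disc and some $w\ne0$.

\emph{Step 4: smoothness.} For fixed $m$, the operator $\mathcal S_\sigma$ is a bounded perturbation of $\mathcal S_0$. By Keldysh's theorem \cite[Chapter V]{GK}, a bounded perturbation of a self-adjoint operator with resolvent in a Schatten class has a complete system of root vectors. We apply this to $\mathcal S_\sigma^*$. It follows that some Riesz projection of $\mathcal S_\sigma$, at an eigenvalue $\lambda$, does not annihilate $w$.

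Applying this projection and a suitable power of $\mathcal S_\sigma-\lambda$, we obtain a nonzero separated solution $R(x)S(\omega)$ that satisfies the boundary condition. Here $S$ is smooth, and $R\in L^2(dx/\mu)$ solves \eqref{ode} with $H=0$.

The point $x_+$ is a regular singular point with exponents $\pm i\sigma A(x_+)/\mu'(x_+)$. Square integrability selects the plus sign, for which the real part is positive. By Frobenius' theorem, $\exp(-i\sigma\int_0^xb/\mu)R$ is smooth on $[0,x_+]$. Thus $e^{-i\sigma\hat t}RS$ equals $e^{-i\sigma t}$ times a smooth function on $\Sigma$. \qed

\begin{thebibliography}{99}
\bibitem{BS} I. Benabbas and B. Said-Houari, \emph{Global existence and asymptotic behavior of the Westervelt--hyperbolic Pennes system}, arXiv preprint, April 2024.
\bibitem{BGS} S. Benzoni-Gavage and D. Serre, \emph{Multi-dimensional hyperbolic partial differential equations}, Oxford University Press, 2007.
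\bibitem{BCL} M. Bongarti, S. Charoenphon and I. Lasiecka, \emph{Vanishing relaxation time dynamics of the Jordan--Moore--Gibson--Thompson equation arising in nonlinear acoustics}, J. Evol. Equ. 21 (2021).
\bibitem{Ca} B. Carter, \emph{Hamilton--Jacobi and Schr\"odinger separable solutions of Einstein's equations}, Comm. Math. Phys. 10 (1968).
\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski and M. Taylor, \emph{Quasilinear wave equations on asymptotically flat spacetimes with applications to Kerr black holes}, arXiv:2212.14093.
\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{Lectures on black holes and linear waves}, Clay Math. Proc. 17 (2013).
\bibitem{Do} D. Dold, \emph{Unstable mode solutions to the Klein--Gordon equation in Kerr--anti-de Sitter spacetimes}, Comm. Math. Phys. 350 (2017).
\bibitem{GK} I. Gohberg and M. Krein, \emph{Introduction to the theory of linear nonselfadjoint operators}, Amer. Math. Soc., 1969.
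\bibitem{GHIW} S. Green, S. Hollands, A. Ishibashi and R. Wald, \emph{Superradiant instabilities of asymptotically anti-de Sitter black holes}, Classical Quantum Gravity 33 (2016).
\bibitem{GT} Y. Guo and I. Tice, \emph{Almost exponential decay of periodic viscous surface waves without surface tension}, Arch. Ration. Mech. Anal. 207 (2013).
\bibitem{HR} S. Hawking and H. Reall, \emph{Charged and rotating AdS black holes and their CFT duals}, Phys. Rev. D 61 (2000).
\bibitem{HV} P. Hintz and A. Vasy, \emph{Global analysis of quasilinear wave equations on asymptotically Kerr--de Sitter spaces}, Int. Math. Res. Not. (2016).
\bibitem{Ho} G. Holzegel, \emph{On the massive wave equation on slowly rotating Kerr--AdS spacetimes}, Comm. Math. Phys. 294 (2010).
\bibitem{HLSW} G. Holzegel, J. Luk, J. Smulevici and C. Warnick, \emph{Asymptotic properties of linear field equations in anti-de Sitter space}, Comm. Math. Phys. 374 (2020).
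\bibitem{HS1} G. Holzegel and J. Smulevici, \emph{Decay properties of Klein--Gordon fields on Kerr--AdS spacetimes}, Comm. Pure Appl. Math. 66 (2013).
\bibitem{HS2} G. Holzegel and J. Smulevici, \emph{Quasimodes and a lower bound on the uniform energy decay rate for Kerr--AdS spacetimes}, Anal. PDE 7 (2014).
\bibitem{HW} G. Holzegel and C. Warnick, \emph{Boundedness and growth for the massive wave equation on asymptotically anti-de Sitter black holes}, J. Funct. Anal. 266 (2014).
\bibitem{KM} C. Kehle and G. Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild--AdS black hole spacetimes}, arXiv:2604.12118.
\bibitem{KRSW} H.-O. Kreiss, O. Reula, O. Sarbach and J. Winicour, \emph{Boundary conditions for coupled quasilinear wave equations with application to isolated systems}, Comm. Math. Phys. 289 (2009).
\bibitem{Na} M. A. Naimark, \emph{On commuting unitary operators in spaces with indefinite metric}, Acta Sci. Math. (Szeged) 24 (1963).
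\bibitem{Tu} A. Tullini, \emph{Boundedness and decay for the conformal wave equation in Schwarzschild--AdS under dissipative boundary conditions}, arXiv:2604.02084.
\end{thebibliography}
\end{document}
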